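\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newcommand{\BC}{\mathbb{C}}
\newcommand{\BK}{\mathbb{K}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CQ}{\mathcal{Q}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CU}{\mathcal{U}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

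\title{Nondeformability of the Grassmannians of lines}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A compact complex manifold $S$ is called globally nondeformable if, in every smooth family over the disc whose other fibres are all isomorphic to $S$, the central fibre is isomorphic to $S$. We prove that the Grassmannian $\Gr(2,N)$ is globally nondeformable for every $N\geqslant 4$. The central fibre is not assumed to be K\"ahler.
\end{abstract}

\section{Introduction}

\subsection{Main result}
Whether a complex structure can jump in a family is one of the oldest questions of deformation theory. By a smooth family we mean a proper holomorphic submersion with connected fibres. A compact complex manifold $S$ is \emph{globally nondeformable} if for every smooth family $\pi:\CX\to\Delta$ over the disc with $X_t\cong S$ for all $t\neq0$, one also has $X_0\cong S$. The degeneration of $\BP^1\times\BP^1$ to a Hirzebruch surface shows that a Hermitian symmetric space need not have this property. For irreducible Hermitian symmetric spaces of compact type (IHSS for short) the problem goes back to Kodaira and Spencer \cite{KS}, who raised it for $\BP^n$. The following is known.

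\begin{thm}\label{known}
Let $S$ be an IHSS and let $\pi:\CX\to\Delta$ be a smooth family with $X_t\cong S$ for $t\neq0$. Then $X_0\cong S$ in each of the following cases:\par
(i) \cite{Siu} $S$ is a projective space.\par
(ii) \cite{Hw} $S$ is a hyperquadric of dimension at least three.\par
(iii) \cite{HM98} $X_0$ is K\"ahler.
\end{thm}

Hwang and Mok later extended (iii) to rational homogeneous spaces of Picard number one \cite{HM05}, with one exception found by Pasquier and Perrin \cite{PP}. The K\"ahler assumption is a real restriction, because a smooth limit of projective manifolds is in general only Moishezon. Global nondeformability was recently proved for Moishezon manifolds of nonnegative Kodaira dimension \cite{Li}. For an IHSS, as far as we know, the K\"ahler assumption has been removed only in the cases (i) and (ii); see the introductions of \cite{Li} and \cite{RW}. We remove it for the Grassmannians of lines.

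\begin{thm}\label{main}
Let $N\geqslant4$ and let $\pi:\CX\to\Delta$ be a smooth family of compact complex manifolds with $X_t\cong\Gr(2,N)$ for all $t\neq0$. Then $X_0\cong\Gr(2,N)$.
\end{thm}

\begin{cor}\label{large}
If one fibre of a smooth family over a connected complex manifold is isomorphic to $\Gr(2,N)$, $N\geqslant 4$, then so is every fibre.
\end{cor}

The case $N=4$ is the hyperquadric of dimension four, and the cases $N\geqslant5$ are new. We do not settle the problem for the remaining IHSS. Our proof uses in an essential way that the tautological bundle has rank two.

\subsection{Outline of the proof}
In the K\"ahler case the lines through a general point of $X_t$ converge to irreducible curves, and \cite{HM98} studies the resulting compact family. A Moishezon manifold $X=X_0$ may contain curves of degree $\leqslant0$. A limit of lines may then be reducible, and bend-and-break is not available. We use only the germ of the space of lines at one well chosen line. As in \cite{Siu} and \cite{Hw}, the starting point is the supply of vector fields on $X$.

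Suppose that $X\not\cong\Gr(2,N)$. After rescaling, the vector fields of the Grassmannian converge to commuting vector fields on $X$. They define a vector group action, whose differential at a general point $x$ is a pencil of linear maps
\[
\rho:E\otimes Q\to T_xX,\qquad \dim E=2,\quad \dim Q=N-2 .
\]
For $e\in Q$ the orbit of $x$ under $E\otimes e$ has dimension at most two. In dimension two, Moishezon manifolds are projective, and this enables us to find one-dimensional orbits $f$ of degree one.

The crucial step takes place on the space $K$ of parametrized lines through $x$, which is smooth of dimension $N-1$ at $f$. We subtract a translation from the Euler vector field of $K$ to get a vector field $R$ vanishing at $f$. (Playing $\BC^*$-actions of Euler type against vector group actions is an idea of \cite{FH}; see also \cite{Liu}.) The eigenvalues of $R$ at $f$ are nonnegative integers and at most one of them is zero. On the other hand, a volume form coming from the nearby fibres gives
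\[
\operatorname{trace}_f(R)\leqslant N-2 .
\]
So the eigenvalues are $0,1,\dots,1$. Applied at a first line, this shows that the Kronecker normal form of $\rho$ contains a block of a certain kind. Applied at a second line, tangent to the image of these blocks, it gives a contradiction.

Section 2 constructs the vector group action. Section 3 finds orbits of degree one. Section 4 studies the Euler vector field on the space of lines, and Section 5 completes the proof.

\subsection*{Notations}
$V$ is a complex vector space of dimension $N\geqslant4$, $S=\Gr(2,V)$, and $\CS\subset V\otimes\CO_S$ is the tautological bundle. Thus $T_S=\CS^*\otimes(V/\CS)$ and $-K_S=\CO(N)$. We fix a family as in Theorem \ref{main} and put $X=X_0$. We freely shrink $\Delta$ and make base changes $t\mapsto t^k$, which do not change $X$. Vector fields and forms on a family are relative ones. The coordinate on $\BC\subset\BP^1$ is $z$. A section of a line bundle and its local equation are denoted by the same letter.

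\section{From degeneration to vector group action}

\begin{lem}\label{triv}
After a base change there is a bimeromorphic map $\Phi:\CX\dashrightarrow S\times\Delta$ over $\Delta$ which is biholomorphic over $\Delta\setminus\{0\}$.
\end{lem}
\begin{proof}
A basis of $\pi_*(K_{\CX/\Delta}^{-1})$ defines a meromorphic map $\CX\dashrightarrow\BP^r\times\Delta$ which embeds each $X_t$, $t\ne0$, anticanonically. The closure of the image gives a holomorphic arc in the Hilbert scheme, lying in the $PGL_{r+1}$-orbit of $[S]$ for $t\neq0$. Compactify the orbit map and apply curve selection. After a base change the arc becomes $g(t)\cdot[S]$ with $g$ meromorphic at $0$, and we compose with $g(t)^{-1}$.
\end{proof}

Let $\CL$ be the line bundle on $\CX$ defined by $\Phi^*\CO(1)$, and let $L=\CL|_X$. As $X$ is diffeomorphic to $S$, it is simply connected, $H^2(X,\BZ)=\BZ c_1(L)$, and $c_1(X)=Nc_1(L)$. By semicontinuity $L$ is big, so $X$ is Moishezon. Hence $H^1(X,\CO_X)=0$ and $\mathrm{Pic}(X)=\BZ L$. We measure degrees of sheaves and of curves by $L$.

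A general complete intersection curve in a projective modification of $X$ has positive intersection with the pull-back of every nonzero effective divisor. Since $L$ is effective, \emph{every nonzero effective divisor on $X$ has positive degree}. In particular the divisor of a nonzero section of $L$ is reduced and irreducible.

Let $\phi:X\dashrightarrow S$ be the restriction of $\Phi$ and let $W$ be the closure of its image. The next lemma is a semistable reduction in the manner of Langton \cite{La} and Koll\'ar \cite{Ko97}.

\begin{lem}\label{nondeg}
We can choose $\Phi$ so that the planes parametrized by $W$ lie in no common hyperplane of $V$ and contain no common nonzero vector.
\end{lem}
\begin{proof}
Let $\BK$ be the field of germs of meromorphic functions at $0\in\Delta$. The Pl\"ucker vector of $\Phi$ is an element $\omega\in\bigwedge^2V\otimes(\pi_*\CL)_0$. In bases it is a square matrix of size $\binom N2$, invertible over $\BK$. For $g\in GL(V\otimes\BK)$ the map $g\circ\Phi$ has Pl\"ucker vector $g\omega$. Let $\ord(g\omega)$ be the least order of its entries. Then
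\[
\tbinom N2\ord(g\omega)\leqslant\ord\det(g\omega)=\ord\det\omega+(N-1)\ord\det g .
\]
So $\mu(g)=\ord(g\omega)-\frac2N\ord\det g\in\frac1N\BZ$ is bounded above. Replacing $\Phi$ and rescaling $\omega$, we may assume that $\mu$ is maximal at $g=1$ and that $\ord\omega=0$.

If all planes of $W$ lie in $\langle e_1,\dots,e_{N-1}\rangle$, then $t$ divides every $\omega_{iN}$, and $g=\mathrm{diag}(1,\dots,1,t^{-1})$ has $\mu(g)\geqslant\frac2N$. If all of them contain $e_1$, then $t$ divides $\omega_{ij}$ for $i,j\geqslant2$, and $g=\mathrm{diag}(t,1,\dots,1)$ has $\mu(g)\geqslant1-\frac2N$. Both contradict maximality.
\end{proof}

Let $B\subset X$ be the common zero locus of the Pl\"ucker coordinates $\omega_{ij}$. Since $W$ is not a point and their divisors on $X$ are prime, $B$ has codimension at least two in $X$. On $X\setminus B$ we have $\phi^*\CO(1)=L$, and we put
\[
\CE=\phi^*\CS^*,\qquad \CQ=\phi^*(V/\CS).
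\]
A torsion-free quotient of $\CE$ or $\CQ$ is given by a meromorphic map to a Grassmannian of subspaces of $V$. This map extends meromorphically across $B$, and the determinant of the quotient is the pull-back of $\CO(1)$. If the quotient is nonzero, the map is nonconstant by Lemma \ref{nondeg}. Therefore
\begin{equation}\label{pos}
\text{every nonzero torsion-free quotient of $\CE$ or $\CQ$ has degree at least $1$.}
\end{equation}

Through $\Phi$, each $\xi\in\mathfrak{sl}(V)$ defines a meromorphic vector field on $\CX$ with poles only along $X$. Let $a\geqslant0$ be the least integer such that $t^a\xi$ is holomorphic for all $\xi$.

\begin{lem}\label{azero}
If $a=0$, then $X\cong S$.
\end{lem}
\begin{proof}
The restricted vector fields integrate to an action of $SL(V)$ on $X$, and $\phi$ is infinitesimally equivariant. The isotropy algebra of a point $y\in X\setminus B$ is contained in that of $\phi(y)$. Since $\dim X=\dim S$, the two are equal. So the orbit of $y$ is open and isomorphic to $S$, hence equal to $X$.
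\end{proof}

\emph{From now on we assume $a>0$, and we shall reach a contradiction.} As $\mathfrak{sl}(V)$ generates $T_S$, the map $t^a(d\Phi)^{-1}$ is holomorphic on $\CX\setminus B$. By the minimality of $a$ it restricts to a nonzero map
\[
\rho:\CE\otimes\CQ\to T_X\quad\text{on }X\setminus B,\qquad\text{with}\quad d\phi\circ\rho=0,\quad\rho\circ d\phi=0 .
\]

For any linear map $\rho:E\otimes Q\to T$ with $\dim E=2$, put
\[
F=\rho(E\otimes Q),\qquad M=\{u:\rho(u\otimes Q)=0\},\qquad Q_0=\{e:\rho(E\otimes e)=0\}.
\]
Let $Q_1$ be the span of the kernels of those maps $\rho(u\otimes\cdot)$ which have maximal rank, and let $F_1=\rho(E\otimes Q_1)$. By Kronecker's normal form \cite[Chapter XII]{Ga}, the pencil is a direct sum of blocks of two kinds. A block of the first kind is a pencil $\BC^{\varepsilon+1}\to\BC^{\varepsilon}$, $\varepsilon\geqslant0$, which is surjective for every $u\neq0$ and whose kernels span $\BC^{\varepsilon+1}$. A block of the second kind is injective for general $u$. So $Q_1$ and $F_1$ are the sums of the sources and of the targets of the blocks of the first kind, and
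\begin{equation}\label{kron}
\rho(u\otimes Q_1)=F_1\qquad\text{for every }u\neq0 .
\end{equation}

At general points of $X$ these spaces define saturated subsheaves
\[
\CM\subset\CE,\qquad\CQ_0\subset\CQ_1\subset\CQ,\qquad\CF_1\subset\CF\subset T_X .
\]
They are subbundles outside an analytic subset $B'\supset B$ of codimension at least two in $X$. We fix $x\in X\setminus B'$ with the following properties.\par
(a) Near $x$ the dimensions of the spaces above and the maximal rank of $\rho(u\otimes\cdot)$ are constant.\par
(b) Every nonconstant map $f:\BP^1\to X$ with $f(0)=x$ is free, that is, $f^*T_X$ is nef. In particular $\deg f\geqslant1$.\par
(c) A general deformation of such a map, keeping $f(0)=x$, avoids $B'$.\par
Properties (b) and (c) hold for almost every $x$, by the usual argument (cf. \cite[II.3]{Ko96}), which needs no projectivity. For (b), apply Sard's theorem to evaluation at $0$ on the countably many smooth strata of $\Hom(\BP^1,X)$. For (c), note that evaluation is a submersion along free maps, so those meeting $B'$ form a nowhere dense analytic subset; apply Sard's theorem to its strata.

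Let $P=\phi(x)$, choose a complement $V=P\oplus Q$, and regard $E=P^*$ as the space of linear forms vanishing on $Q$. Unless another point is indicated, $\rho:E\otimes Q\to T_xX$ denotes the value of $\rho$ at $x$. The vector space
\[
A=E\otimes Q=\Hom(P,Q)
\]
is an affine chart of $S$ centred at $P$. Its complement is the zero divisor of a Pl\"ucker coordinate $s=u_1\wedge u_2$, where $u_1,u_2$ is a basis of $E$. Let $H=\{s=0\}\subset\CX$ and let $Y:\CX\setminus H\to A$ be the map given by $\Phi$.

An element $b\in A\subset\mathfrak{sl}(V)$ acts on the chart by translation. We write $\xi_b$ for the holomorphic vector field $t^ab$ on $\CX$. These fields commute, so the vector group $A$ acts on $\CX$. It preserves $H$, and $\xi_b(Y)=t^ab$. On $X\setminus H$ we have $\CE=E\otimes\CO$, $\CQ=Q\otimes\CO$ and $\xi_b(y)=\rho_y(b)$. Hence on $X$ the action preserves $Y$, $\rho$, and the sheaves defined by $\rho$.

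Since $\Phi$ is bimeromorphic, the action extends to a meromorphic map $\BP(A\oplus\BC)\times\CX\dashrightarrow\CX$. So for a subspace $A'\subset A$ on which $\rho$ is injective, the orbit map $A'\to X$ of $x$ extends meromorphically to $\BP(A'\oplus\BC)$. The stabilizer of $x$ in $A'$ is then finite, hence trivial.

\begin{defn}
For $0\neq\tau=\rho(b)\in F$, the orbit with velocity $\tau$ is the map $f_\tau:\BP^1\to X$ given by $f_\tau(z)=\exp(z\xi_b)\cdot x$.
\end{defn}

It does not depend on the choice of $b$, and its degree depends only on the direction of $\tau$. The section $f_\tau^*s$ vanishes at $\infty$ and nowhere else.

\section{Orbits of degree one}

We use the following standard fact. A local holomorphic vector field on $X$ which is tangent to a curve or a surface lifts to its normalization \cite{Se}, and in the case of a surface to the minimal resolution \cite{BW}.

\subsection{Twisted vector fields}
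The first case is the one met in Wahl's theorem \cite{Wa}.

\begin{lem}\label{twist}
Let $\CN\subset\CF$ be an $A$-invariant saturated subsheaf of rank one and positive degree, which is a subbundle at $x$ with fibre $\BC\tau$. Then $\CN\cong L$ and $\deg f_\tau=1$. Moreover there is a section $\xi'$ of $T_X\otimes L^{-1}$, tangent to $H\cap X$, such that $\xi=s\xi'$ satisfies $\xi(Y)=0$ and $\xi\circ f_\tau=f_\tau'$.
\end{lem}
\begin{proof}
By invariance $f=f_\tau$ is tangent to the line bundle $\CN$. Local generators of $\CN$ therefore lift to $\BP^1$, giving a nonzero map $f^*\CN\to T_{\BP^1}$. As $\CN\subset\ker d\phi$, they are tangent to the reduced divisor $H\cap X$. Since $f^*s$ vanishes at $\infty$, their lifts vanish at $\infty$. Hence $\deg\CN\cdot\deg f\leqslant1$, and both degrees equal $1$. Let $\xi'$ be the inclusion $L\cong\CN\subset T_X$. The lift of $s\xi'$ is nonzero and vanishes twice at $\infty$, so it equals $\partial_z$ after scaling.
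\end{proof}

\subsection{Orbits of dimension two}

\begin{prop}\label{surface}
Let $e\in Q$ with $\dim\rho(E\otimes e)=2$. Then $\deg f_\tau=1$ for at least one direction $[\tau]\in\BP(\rho(E\otimes e))$. If this holds for infinitely many directions, it holds for all of them.
\end{prop}

Put $\xi_i=\xi_{u_i\otimes e}$ and let $\Pi\cong\BC^2$ be the orbit of $x$ under $E\otimes e$. Let $\iota:Z\to X$ be the minimal resolution of the normalization of $\overline\Pi$. It is a smooth Moishezon surface, hence projective, and it is an equivariant compactification of $\Pi$ in the sense of \cite{HT}. With $C$ running over the boundary curves of $Z$, write
\[
-K_Z=(\xi_1\wedge\xi_2=0)=\sum m_CC,\qquad(\iota^*s=0)=\sum d_CC .
\]
Here $d_C\geqslant0$, and $m_C\geqslant1$ because $\xi_1,\xi_2$ are tangent to $C$. The inequality below is a variant of the lifting of Pfaff fields in \cite{ADK}.

\begin{lem}\label{bivector}
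In a local trivialization of $\CL$, the bivector field $\beta=\xi_1\wedge\xi_2/s$ and the vector field $\beta(ds/s)$ are holomorphic on $\CX$. The latter vanishes at every point of $X_t$, $t\neq0$, whose plane contains $e$. Moreover $m_C>d_C$ for every $C$.
\end{lem}
\begin{proof}
On $S$ consider $\psi:\CS^*\to T_S$, $\alpha\mapsto\alpha\otimes(e\bmod\CS)$. For $t\neq0$ we have $\xi_i=t^a\psi(u_i)$, so $\beta=t^{2a}\bigwedge^2\psi$ is holomorphic. At a plane $P'\not\ni e$ the image of $\psi$ is tangent to $\Gr(2,P'+\BC e)$. If $s(P')=0$, then $s$ vanishes on all of $\Gr(2,P'+\BC e)$, because $u_1(e)=u_2(e)=0$. Hence $\psi^*(ds/s)$ is holomorphic, and $\beta(ds/s)$ is the image under $\psi$ of a holomorphic section. It vanishes where $e\in P'$, since $\psi$ does. Thus both fields are holomorphic outside $H\cap X$, and Hartogs' theorem applies.

The field $\beta(ds/s)$ is tangent to $\Pi$, so it lifts to $Z$. At a general point of $C$ take coordinates $(y_1,y_2)$ with $C=\{y_1=0\}$. Up to units, $\beta=y_1^{m_C-d_C}\partial_{y_1}\wedge\partial_{y_2}$ and $s=y_1^{d_C}$. If $d_C>0$, the holomorphy of $\beta(ds/s)$ forces $m_C-d_C\geqslant1$. If $d_C=0$ there is nothing to prove.
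\end{proof}

\begin{lem}\label{conic}
The pair $(Z,\iota^*L)$ is not $(\BP^2,\CO(2))$.
\end{lem}
\begin{proof}
Otherwise the boundary is a line $C$ with $m_C=3$ and $d_C=2$, and $\iota$ does not contract $C$. Let $o\in X$ be the image of a general point of $C$. Choose a holomorphic function $g$ on $\CX$ near $o$ such that $y_2=g\circ\iota$ is a coordinate along $C$ at that point. In the coordinates of the last proof, $\beta$ is a unit times $y_1\partial_{y_1}\wedge\partial_{y_2}$ and $s$ is a unit times $y_1^2$. So $\beta(o)=0$, while the holomorphic function $c=\beta(dg,ds/s)$ does not vanish at $o$. The vector field $\zeta=c^{-1}\beta(dg,\cdot)$ on $\CX$ then satisfies
\[
\zeta(o)=0,\qquad\zeta(t)=0,\qquad\zeta(s)=s .
\]
Let $s_j$ run over a basis of the Pl\"ucker coordinates in $\bigwedge^2(V/\BC e)^*$. The ratios $s_j/s$ are killed by $\xi_1$ and $\xi_2$, so $\zeta(s_j)=s_j$.

Choose formal coordinates $t,x_1,\dots,x_n$ at $o$ consisting of generalized eigenvectors of $\zeta$. An eigenvector of eigenvalue $1$ contains no monomial $t^k$, $k\geqslant 0$. So every $s_j$ lies in $(x_1,\dots,x_n)$, and no power of $t$ lies in the ideal generated by the $s_j$. By the Nullstellensatz the $s_j$ have common zeros with $t\neq0$ arbitrarily close to $o$. The plane at such a point contains $e$, so $c$ vanishes there by Lemma \ref{bivector}. This contradicts $c(o)\neq0$.
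\end{proof}

\begin{proof}[Proof of Proposition \ref{surface}]
A ruling of a smooth equivariant compactification of $\Pi$ is preserved by the connected group $\BC^2$, which acts on its base by translations. So its fibres cut out a family of parallel lines on $\Pi$.

Suppose that $Z=\BP^2$. The boundary is a line with $m_C=3$, so $\iota^*L=\CO(1)$ by Lemmas \ref{bivector} and \ref{conic}. An orbit has degree one exactly when it is a line of $\BP^2$. The group acts by commuting unipotent matrices, so this is an algebraic condition on the direction. It holds for some direction, as one sees from the ruling of the blow-up of a fixed point.

Otherwise $Z$ has a ruling, say by the lines $y_1=\mathrm{const}$ for linear coordinates $(y_1,y_2)$ on $\Pi$ centred at $x$. If the closure $\ell$ of an orbit is a smooth curve with $\ell^2=0$, then Lemma \ref{bivector} gives $1\leqslant L\cdot\ell<-K_Z\cdot\ell=2$. In particular the fibres have degree one.

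Now let $\ell$ be the closure of an orbit in any other direction. We may assume that it is $\{y_2=0\}$. It is a section of the ruling, hence smooth, and $\ell^2\geqslant0$ since it moves. If $\ell^2=0$ it has degree one. If $\ell^2>0$, then $h^0(Z,\ell)\geqslant3$ by Riemann--Roch. The divisor $G=\ell-(y_2)$ is supported on the boundary. So $H^0(Z,G)$ is a translation invariant space of polynomials of dimension at least three. It contains $y_2$, and its elements have degree at most one in $y_2$. By differentiation it contains $y_1$. For all but finitely many $c$ the effective divisor $(y_2-cy_1)+G$ has no boundary component, as this is true for $c=0$. Thus all but finitely many directions have degree $L\cdot\ell$. If infinitely many directions have degree one, it follows that $L\cdot\ell=1$.
\end{proof}

\section{Euler vector fields on the space of lines}

Throughout this section $f=f_\tau$ is an orbit of degree one. We use the following remark repeatedly. Let $R$ be a derivation of an analytic local algebra preserving the maximal ideal $\fm$. Looking at $\fm^j/\fm^{j+1}$, we get:
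\begin{equation}\label{eigen}
\text{if $R(h)=ch$ and $h\in\fm^j\setminus\fm^{j+1}$, then $c\bmod\fm$ is a sum of $j$ eigenvalues of $R$ on $\fm/\fm^2$.}
\end{equation}

\subsection{The vertex map}
Fix a section $\sigma$ of $\pi$ through $x$. Let $\CK$ be a small neighbourhood of $f$ in the space of maps $\gamma:\BP^1\to X_t$, $t\in\Delta$, with
\[
\gamma(0)=\sigma(t),\qquad\gamma(\infty)\in H .
\]
Let $K$ be its fibre over $t=0$. Since $f$ is free and $\deg f^*T_X=N$, the first condition defines a smooth space of relative dimension $N$ over $\Delta$. The section $f^*s$ has a simple zero at $\infty$. So $H$ is smooth at $f(\infty)$, and the second condition is transversal to the reparametrization $z^2\partial_z$. Hence $\CK$ is smooth over $\Delta$ of relative dimension $N-1$.

A tangent vector at $\gamma$ is a section of $\gamma^*T_{\CX/\Delta}$ which vanishes at $0$ and is tangent to $H$ at $\infty$. It is determined by its Taylor series at $0$. So in any local coordinates at $x$, the Taylor coefficients of $\gamma-f$ generate the maximal ideal of $K$ at $f$.

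For $t\neq0$ the curve $\gamma$ is a line of $S$ leaving the chart at $z=\infty$. By continuity we have, for all $\gamma\in\CK$,
\[
Y(\gamma(z))=Y(\sigma(t))+z\,\eta(\gamma),
\]
where $\eta:\CK\to E\otimes Q$ is holomorphic with values of rank at most one. For $t\neq0$, $\eta$ is an open embedding of $\CK_t$ into the cone of tensors of rank one. We have $\eta(f)=0$, while $\eta|_K\not\equiv0$ because a general $\gamma\in K$ avoids $B$. The \emph{Euler vector field} $\Theta(\gamma)=z\gamma'(z)$ satisfies $\Theta\eta=\eta$.

The local ring of $\CK$ at $f$ is factorial, so
\[
\eta=p\otimes q,\qquad p:\CK\to E,\quad q:\CK\to Q\ \text{ holomorphic}.
\]
Write $p|_K=h\bar p$, where the two components of $\bar p$ are coprime.

\begin{defn}
The vertex map is the meromorphic map $v=[\bar p]:K\dashrightarrow\BP(E)$. Its indeterminacy locus is $\Sigma=\{\bar p=0\}$.
\end{defn}

The map $v$ depends only on $\eta$, and it is invariant under $\Theta$.

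\begin{lem}\label{basic}
(1) If $\gamma\in\Sigma$, then $\eta|_K$ vanishes to order at least two at $\gamma$.\par
(2) For $e\in Q$ the formula $D_e(\gamma)=z\,\xi_{\bar p(\gamma)\otimes e}\circ\gamma$ defines a holomorphic vector field on $K$. It kills $\eta$ and preserves $v$.
\end{lem}
\begin{proof}
(1) The zero locus of $p$ in $\CK$ is defined by two equations and passes through $\gamma$. It is a proper subset of $K$, because $\eta$ has no zero for $t\neq0$. So it is a hypersurface of $K$, and $h(\gamma)=0$. Hence $p|_K=h\bar p$ vanishes twice at $\gamma$.

(2) For $t\neq0$, the section $z\,\xi_{p\otimes e}\circ\gamma$ is the vector field on $\CK_t$ which moves $\eta$ with velocity $t^ap\otimes e$. As a section over $\CK\times\BP^1$ it is holomorphic outside $\{t=0,z=\infty\}$, hence everywhere. So it is a holomorphic vector field on $\CK$, whose restriction $hD_e$ to $K$ kills $\eta$. Where $h\neq0$, therefore, $D_e(\gamma)$ has no pole at $\infty$ and is tangent to $H$ there. By continuity this holds on all of $K$.
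\end{proof}

\begin{lem}\label{contract}
Let $K'\subset K$ be a reduced analytic germ at $f$ to which $\Theta$ is tangent. Let $\xi$ be a vector field on $X$ with $\xi(Y)=0$ and $\xi\circ f=f'$. Suppose that $\gamma\mapsto z\,\xi\circ\gamma$ is a holomorphic vector field on $K'$.\par
(1) If $\eta|_{K'}$ vanishes to order at least two at $f$, then $\eta|_{K'}=0$.\par
(2) A holomorphic function on $K'$ killed by $\Theta$ and by $z\xi$ is constant.
\end{lem}
\begin{proof}
Take coordinates at $x$ in which $\xi$ is constant. Then $R=\Theta-z\xi$ multiplies the $j$-th Taylor coefficient of $\gamma-f$ by $j$. So $R$ vanishes at $f$, and its eigenvalues on $\fm/\fm^2$ are at least $1$. Since $R\eta=\eta$, both assertions follow from \eqref{eigen}.
\end{proof}

\begin{cor}\label{constant}
In the situation of Lemma \ref{twist}, $v$ is holomorphic and constant near $f_\tau$.
\end{cor}
\begin{proof}
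The section $z\,\gamma^*s$ of $\gamma^*L$ is holomorphic, so $z\,\xi\circ\gamma=(z\,\gamma^*s)\,\xi'\circ\gamma$ is a vector field on $K$. It kills $\eta$ and so preserves $v$. Apply Lemma \ref{contract} with $K'=K$, together with Lemma \ref{basic}(1).
\end{proof}

\begin{prop}\label{regular}
If $\tau\in\rho(E\otimes e)$ and $\dim\rho(E\otimes e)=2$, then $v$ is holomorphic at $f$.
\end{prop}
\begin{proof}
Suppose that $f\in\Sigma$. The set $\Sigma$ has pure codimension two in $K$. For $0\neq u\in E$ let $K_u$ be the reduced hypersurface $\{\bar p\wedge u=0\}$. Two of these with different $[u]$ meet exactly along $\Sigma$. Shrink $K$ so that $\{\eta=0\}$ has finitely many irreducible components. Then for all but finitely many $[u]$, no branch of $K_u$ lies in $\{\eta=0\}$. Call such $u$ admissible.

On $K_u\setminus\Sigma$ the field $z\,\xi_{u\otimes e}\circ\gamma$ is a multiple of $D_e$, so it is tangent to $K_u$ and kills $\eta$. By continuity it is a holomorphic vector field on all of $K_u$. For admissible $u$, the components of $\Sigma$ are components of $K_u\cap\{\eta=0\}$ by dimension, so the flow of this field preserves $\Sigma$. At time $c$ the flow sends $\gamma(z)$ to $\exp(cz\xi_{u\otimes e})\gamma(z)$, and hence $f_{\tau'}$ to $f_{\tau'+c\rho(u\otimes e)}$. Since the admissible vectors span $E$, we get $f_{\tau'}\in\Sigma$ for every $\tau'\in\rho(E\otimes e)$ close to $\tau$.

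Choose such a $\tau'=\rho(u\otimes e)$ with $u$ admissible. By Lemma \ref{basic}(1), $\eta$ vanishes twice at $f_{\tau'}$. Lemma \ref{contract}(1), applied at $f_{\tau'}$ to $K_u$ and $\xi_{u\otimes e}$, shows that $\eta$ vanishes on $K_u$ near $f_{\tau'}$. This contradicts admissibility.
\end{proof}

\begin{cor}\label{good}
Let $e\in Q$ with $\dim\rho(E\otimes e)=2$. There is $0\neq u\in E$ such that $f_{\rho(u\otimes e)}$ has degree one, and $v$ is holomorphic at this orbit with value $[u]$.
\end{cor}
\begin{proof}
Let $I\subset\BP(E)$ be the set of $[u]$ for which $f_{\rho(u\otimes e)}$ has degree one. It is nonempty by Proposition \ref{surface}. By Proposition \ref{regular}, $\kappa([u])=v(f_{\rho(u\otimes e)})$ is a well defined map $I\to\BP(E)$. Suppose that it has no fixed point.

Let $[u]\in I$ and $\kappa([u])=[u']$. The flow of $D_e$ preserves $v$, so it carries $f_{\rho(u\otimes e)}$ to the orbits $f_{\rho((u+cu')\otimes e)}$ for small $c$. Thus $I$ contains a neighbourhood of $[u]$ on which $\kappa$ is constant. By Proposition \ref{surface}, $I=\BP(E)$. Then $\kappa$ is a constant map, and it has a fixed point after all.
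\end{proof}

\subsection{The trace inequality}

\begin{prop}\label{trace}
Assume that $v$ is holomorphic at $f=f_\tau$, that $v(f)=[u]$, and that $\tau=\rho(u\otimes e)$ for some $e\in Q$. Then:\par
(1) $dv\neq0$ at $f$.\par
(2) No nonzero tangent vector of $K$ at $f$ vanishes to order two at $z=0$.\par
(3) $\rho(E\otimes e)\not\subset\rho(u\otimes Q)$.
\end{prop}
\begin{proof}
Complete $u$ to a basis $u,u'$ of $E$. Changing $h$ by a unit, we may assume that $\bar p=u+gu'$, where $g$ is holomorphic and $g(f)=0$. Put $\xi=\xi_{u\otimes e}$ and $\xi^+=\xi_{u'\otimes e}$. The vector field
\[
R=\Theta-D_e,\qquad R(\gamma)=z\gamma'-z\,(\xi+g(\gamma)\xi^+)\circ\gamma,
\]
vanishes at $f$ and kills $g$.

We first compute its linear part $J$ on $T_fK$. Take coordinates at $x$ in which $\xi$ is constant. Then $\xi^+$ is constant along $f$, because it commutes with $\xi$. So
\begin{equation}\label{linear}
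J\delta=z\,\delta'(z)-dg(\delta)\,z\,\xi^+(x),\qquad dg\circ J=0 .
\end{equation}
On $\ker dg$ the map $J$ is $z\partial_z$. As tangent vectors vanish at $z=0$, it is diagonalizable there with positive integer eigenvalues. If $dg\neq0$, the remaining eigenvalue is $0$.

Next we bound the trace of $J$. On $\CK\times\BC^*$, with coordinate $\lambda$ on the second factor, consider the map $(\lambda p,\lambda^{-1}q)$ to $E\oplus Q$. For $t\neq0$ it is locally biholomorphic on the fibres. The pull-back of the standard volume form has weight $2-(N-2)$ in $\lambda$ and vanishes only along $t=0$. So it can be written as
\[
t^m\,\lambda^{4-N}\,\Omega\wedge d\lambda/\lambda ,
\]
where $\Omega$ is a nowhere vanishing relative $(N-1)$-form on $\CK$. We take divergences with respect to $\lambda^{4-N}\Omega\wedge d\lambda/\lambda$.

For $t\neq0$ let $\widetilde\Theta$ be the pull-back of the Euler field of $Q$, and let $\widetilde D$ be the pull-back of the constant field $t^ae$ on $Q$. They kill $\lambda p$, and their divergences are $N-2$ and $0$. Their components along $\CK$ are $\Theta$ and $\lambda z\,\xi_{p\otimes e}\circ\gamma$, which are holomorphic at $t=0$ by the proof of Lemma \ref{basic}. Their components along $\BC^*$ are determined by the condition of killing $\lambda p$. These have no pole along $t=0$ either, since $p|_K\not\equiv0$. So both fields restrict to $K\times\BC^*$, with the same divergences.

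On $K\times\BC^*$ the function $\lambda h$ is a component of $\lambda p$. Hence, where $h\neq0$, the field $\widetilde\Theta-(\lambda h)^{-1}\widetilde D$ has divergence $N-2$ and kills $\lambda h$. Its component along $K$ is $R$, so it equals $R-c\,\lambda\partial_\lambda$ with $c=R(h)/h$. It follows that
\[
\dv_\Omega R=N-2-(N-4)\,c .
\]
If $N>4$, this identity shows that $c$ is holomorphic, and then $c(f)\geqslant0$ by \eqref{eigen}. So for every $N\geqslant4$,
\[
\operatorname{trace}J=(\dv_\Omega R)(f)\leqslant N-2 .
\]

Since $\dim K=N-1$, this forces $dg\neq0$, which is (1). It also forces $J$ to be the identity on $\ker dg$. So every $\delta\in\ker dg$ is linear in $z$. The kernel of $J$ is spanned by a vector $\delta_0$ with $dg(\delta_0)=1$, and \eqref{linear} gives $\delta_0=z\,\xi^+(x)$. Thus every tangent vector is linear in $z$, which proves (2). Finally, if $\xi^+(x)=\rho(u\otimes e')$ for some $e'\in Q$, then $\delta_0=D_{e'}(f)$. As $D_{e'}$ preserves $v$, we get $dg(\delta_0)=0$, a contradiction. This proves (3).
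\end{proof}

\section{Proof of main result}

We keep the assumption $a>0$.

\begin{lem}\label{rankone}
If $\CF_1$ has rank one, then $\deg\CF_1\leqslant0$.
\end{lem}
\begin{proof}
Otherwise Lemma \ref{twist} and Corollary \ref{constant} give an orbit $f_\tau$ of degree one, with $\tau\in F_1$, near which $v$ is a constant $[u]$. By \eqref{kron}, $\tau\in\rho(u\otimes Q)$. This contradicts Proposition \ref{trace}(1).
\end{proof}

Recall that in a linear space of maps of rank at most one, either all the maps vanish on a common hyperplane or all their images lie in a common line.

\begin{lem}\label{ranktwo}
There is $e\in Q$ with $\dim\rho(E\otimes e)=2$.
\end{lem}
\begin{proof}
Suppose not. Then either $\dim M=1$, or $M=0$ and $\dim F=1$.

In the second case $Q\to\Hom(E,F)$ is surjective, so $Q_1=Q$ and $\CF_1=\CF$. The map $\CQ/\CQ_0\to\CE^*\otimes\CF$ is generically bijective. By \eqref{pos} we get $1\leqslant\deg(\CQ/\CQ_0)\leqslant2\deg\CF-1$, contradicting Lemma \ref{rankone}.

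In the first case choose $e$ with $\rho(E\otimes e)=\BC\tau\neq0$, and let $\CN$ be the saturation of $\rho(\CE\otimes e)$. By \eqref{pos}, $\deg\CN\geqslant\deg(\CE/\CM)\geqslant1$. Lemma \ref{twist} shows that $\deg f_\tau=1$, $\deg(\CE/\CM)=1$ and $\deg\CM=0$. By Corollary \ref{constant}, $v$ is a constant $[u]$ near $f_\tau$. If $u\notin M$, then $\tau\in\BC\rho(u\otimes e)$, against Proposition \ref{trace}(1). So $u\in M$.

Take a general $\gamma\in K$, avoiding $B'$. As $\eta(\gamma)\in u\otimes Q$, the linear form $u$ gives a nonzero section of $\gamma^*\CE$ vanishing at $\infty$. Its image in $\gamma^*(\CE/\CM)\cong\CO(1)$ vanishes at $0$ and at $\infty$, so it is zero. Hence $u$ is a nonzero section of $\gamma^*\CM\cong\CO$ with a zero, which is absurd.
\end{proof}

\begin{prop}\label{block}
We have $\dim F_1\geqslant2$.
\end{prop}
\begin{proof}
By Lemma \ref{ranktwo} and Corollary \ref{good}, some orbit $f$ satisfies the hypotheses of Proposition \ref{trace}. Property (2) of that proposition is open, and $v$ is nonconstant by (1). So we can choose $\gamma\in K$ which avoids $B'$, at which (2) holds, and such that $\rho(u\otimes\cdot)$ has maximal rank for $u=\bar p(\gamma)$. Let $U\subset Q$ be the kernel of this map.

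For $e\in U$ the tangent vector $D_e(\gamma)$ vanishes twice at $z=0$, so it is zero. That is,
\[
\rho_{\gamma(z)}(u\otimes U)=0\qquad\text{for all }z\in\BC .
\]
By semicontinuity and property (a) of $x$, for $z$ near $0$ the map $\rho_{\gamma(z)}(u\otimes\cdot)$ has maximal rank and its kernel is exactly $U$.

The tensor $\eta(\gamma)=d\phi(\gamma'(0))\in u\otimes Q$ is killed by $\rho$, so it lies in $u\otimes U$. Hence all the planes $\phi(\gamma(z))$ lie in $P\oplus U$. The image of $P\oplus U$ in $\gamma^*\CQ$ is therefore a subbundle $\CU$ with trivial quotient. By the previous paragraph, $\gamma^*\CQ_0\subset\CU\subset\gamma^*\CQ_1$. Using \eqref{pos} we obtain
\[
\deg(\CU/\gamma^*\CQ_0)=\deg(\CQ/\CQ_0)\geqslant1 .
\]
In particular $\CU/\gamma^*\CQ_0\neq0$.

The form $u$ generates the subbundle $\CO(1)$ of $\gamma^*\CE\cong\CO(1)\oplus\CO$, and $\rho$ vanishes on $\CO(1)\otimes\CU$. So $\rho$ induces an injection of sheaves
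\[
\CU/\gamma^*\CQ_0\hookrightarrow\mathcal{H}om\big(\gamma^*\CE/\CO(1),\gamma^*\CF_1\big)\cong\gamma^*\CF_1 .
\]
Thus $\CF_1\neq0$. If it had rank one it would have positive degree, which Lemma \ref{rankone} excludes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Assume that $a>0$, and consider the maps $\rho(\cdot\otimes e):E\to F_1$ for $e\in Q_1$. By Proposition \ref{block} their images do not lie in a common line, and by \eqref{kron} they have no common kernel. So $\dim\rho(E\otimes e)=2$ for some $e\in Q_1$. Let $u$ be given by Corollary \ref{good}. By \eqref{kron},
\[
\rho(E\otimes e)\subset F_1=\rho(u\otimes Q_1)\subset\rho(u\otimes Q).
\]
This contradicts Proposition \ref{trace}(3). Hence $a=0$, and $X\cong S$ by Lemma \ref{azero}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{large}]
We have $H^1(S,T_S)=0$. By semicontinuity, the points of the base where $H^1(X_t,T_{X_t})=0$ form the complement of a proper analytic subset. This open set is connected, and the isomorphism class of the fibre is locally constant on it by the Fr\"olicher--Nijenhuis theorem. So all fibres over it are isomorphic to $S$. Any other point of the base is the centre of a disc whose remaining points lie in this open set, and Theorem \ref{main} applies.
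\end{proof}

\end{document}
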